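\documentclass[a4paper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{letteredthm}{Theorem}
\renewcommand{\theletteredthm}{\Alph{letteredthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title{Isoperimetric functions in all dimensions\\
for Thompson's groups $F$ and $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

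\begin{document}
\maketitle

\begin{abstract}
In this paper we determine the higher-dimensional Dehn functions of Thompson's
groups $F$ and $T$, and of their $n$-ary analogues $F_n$ and $T_n$.

Let $G$ be one of these groups and let $k \geq 1$. We prove that the
$k$-dimensional Dehn function of $G$, in both its homotopical and its
homological form, is equivalent to $l^{(k+1)/k}$. Thus $G$ has the isoperimetric
behaviour of Euclidean space in every dimension. This answers a question of
Zaremsky for $F$ and $T$. For $k \geq 2$, only polynomial upper bounds were
previously available.

The proof contracts $G$ through a space of marked forests, and then pulls the
contraction down into $G$ by a random map under which each cell has bounded
expected cost.
\end{abstract}

\tableofcontents

\section{Introduction}

The Dehn function of a finitely presented group measures how many relations are
needed to show that a word is trivial or, equivalently, how much area is needed
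to fill a loop. When the group is of type $\mathrm{F}_\infty$ one can pose the
same problem in every dimension. Filling $k$-spheres by balls leads to the
\emph{$k$-dimensional Dehn function} $\delta^k$, and filling $k$-cycles by chains
leads to the \emph{filling volume function} $\FV^{k+1}$. Definitions are given in
Section~\ref{sec:filling}. In a Euclidean space of dimension greater than $k$,
both functions grow like $l^{(k+1)/k}$.

We will be concerned with Thompson's groups $F \leq T \leq V$, and with the groups
$F_n \leq T_n$ obtained by using $n$-ary in place of binary subdivisions, so that
$F = F_2$ and $T = T_2$. All of these are of type $\mathrm{F}_\infty$
\cite{BrownGeoghegan, Brown}. They also contain free abelian subgroups of every
rank, so their filling functions are of interest in every dimension.

In dimension one these functions have a long history. Guba and Sapir
\cite{GubaSapir} found a subexponential isoperimetric function for $F$. Guba then
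found polynomial ones for $F$, $T$ and $V$ \cite{Guba98, Guba00}, and eventually
proved that the Dehn function of $F$ is quadratic \cite{Guba06}. Quadratic bounds
have since been obtained for $T$ by Migliorini \cite{Migliorini} and for $F_n$ by
Zhang \cite{Zhang}. These results suggest the following question of Zaremsky
\cite[Problem~2.5]{Zaremsky}.

\begin{quest} \label{q1}
Are the higher-dimensional Dehn functions of $F$, $T$ and $V$ those of Euclidean
space?
\end{quest}

The strongest result in this direction is a recent theorem of Weis \cite{Weis}:
the higher filling functions of the Higman--Thompson groups are bounded by
polynomials. It is proved by pushing chains down to a sublevel set in a CAT(0)
cube complex, and it leaves Question~\ref{q1} open. We answer the question for
$F$ and for $T$.

\begin{letteredthm} \label{thmA}
Let $n \geq 2$ and let $G$ be $F_n$ or $T_n$. Then, for every $k \geq 1$,
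$$\delta^k_G(l) \simeq \FV^{k+1}_G(l) \simeq l^{(k+1)/k}.$$
\end{letteredthm}

The case $k=1$ gives a new proof of the quadratic bounds quoted above, and extends
them to all the groups $T_n$. Our argument depends on the cyclic order preserved
by $T_n$, and we do not settle Question~\ref{q1} for $V$.

The strategy is taken from Dison's work on subdirect products and Bestvina--Brady
groups \cite{Dison}; see also \cite{ABDDY}. One first fills in a larger space,
where fillings are easy to find, and then \emph{pulls down} the filling into the
group. The volume of the result is bounded by the number of cells multiplied by
the cost of replacing the worst cell; this is Dison's estimate for
area-penetration pairs \cite[Section~6]{Dison}. For a Bestvina--Brady group both
factors are quadratic, and the outcome is a quartic bound. In our situation the
first factor is already Euclidean, so we can afford no loss at all in the second.
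We therefore pull down at random, and replace the cost of the worst cell by the
expected cost of a given cell.

After fixing notation and definitions in Sections~\ref{sec:notation}
and~\ref{sec:filling}, we develop this form of the estimate for arbitrary groups
in Section~\ref{sec:random}. Roughly, a group is \emph{randomly contractible} if
each of its balls can be contracted in linear time in such a way that the distance
between the paths of two nearby points has bounded moments.

\begin{letteredthm} \label{thmB}
Let $G$ be a randomly contractible group of type $\mathrm{F}_\infty$. Then
$\delta^k_G(l) \preceq l^{(k+1)/k}$ and $\FV^{k+1}_G(l) \preceq l^{(k+1)/k}$ for
every $k \geq 1$.
\end{letteredthm}

The proof of Theorem~\ref{thmB} assembles several known ideas. Random fillings,
and the use of a crude polynomial bound to obtain a sharp one, appear in the work
of Leuzinger and Young on arithmetic groups \cite{LeuzingerYoung}. The crude bound
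comes from a subdivision argument like those of Gromov \cite{Gromov93} and Riley
\cite{Riley}. The passage from cone inequalities to Euclidean inequalities is due
to Gromov \cite{Gromov83} and Wenger \cite{Wenger}; we include a discrete version.

Sections~\ref{sec:forests}--\ref{sec:contract} contain the main work of the paper,
which is the proof of the following result.

\begin{letteredthm} \label{thmC}
The groups $F_n$ and $T_n$ are randomly contractible.
\end{letteredthm}

Here the larger space consists of forests, as in the complexes of Stein
\cite{Stein} and Farley \cite{Farley}, together with at most three marked points,
which resemble the pointers of Belk and Brown \cite{BelkBrown}. We contract the
group through this space using only changes that take place close to a mark. A
forest is pulled down to a group element by joining its trees together in a random
pattern, chosen so that the trees close to a mark end up close to the root. The
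pattern is a re-rooted form of the randomised search tree of Seidel and Aragon
\cite{SeidelAragon}, and the idea of keeping a few positions cheap to reach is that
of finger search trees \cite{GMPR}.

Finally, in Section~\ref{sec:lower}, we establish the lower bounds and deduce
Theorem~\ref{thmA}.

\section{Notation} \label{sec:notation}

For $f, g : \N \rightarrow [0,\infty)$, we write $f \preceq g$ when some $C \in \N$
satisfies $f(l) \leq Cg(Cl+C)+Cl+C$ for all $l$, and $f \simeq g$ when
$f \preceq g \preceq f$. For a non-negative random variable $\xi$ and $p \geq 1$,
write $\|\xi\|_p = (\E\,\xi^p)^{1/p}$. Chains have integer coefficients, and $|c|$
is the sum of the absolute values of the coefficients of $c$. A $0$-cycle is a
$0$-chain whose coefficients sum to zero.

The letter $C$ denotes a constant which may change from one occurrence to the
next. It may depend on the group, on the structures fixed for that group, and on
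the dimension $k$. A constant $C_p$ may in addition depend on $p$.

\section{Filling functions} \label{sec:filling}

The material in this section is standard; see \cite{AWP, BBFS, Young}. Let $G$ be
a group of type $\mathrm{F}_\infty$. Choose a $K(G,1)$ with finite skeleta whose
$2$-skeleton is a presentation complex, and let $\mc{K}$ be its universal cover.
We identify the vertices of $\mc{K}$ with $G$, and write $\bC_*$ for the cellular
chain complex of $\mc{K}$.

\begin{defn}
For a $k$-cycle $z \in \bC_k$, let $\Fill(z) = \min\{|c| : \partial c = z\}$, and let
$$\FV^{k+1}_G(l) = \max\{\Fill(z) : z \text{ is a $k$-cycle with } |z| \leq l\}.$$
\end{defn}

A map from a $k$-sphere or $k$-ball to $\mc{K}^{(k)}$ is \emph{admissible} if the
preimage of the open $k$-cells is a disjoint union of open balls, each mapped
homeomorphically onto a cell. Its \emph{volume} is the number of these balls.

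\begin{defn}
Let $\delta^k_G(l)$ be the least number $v$ such that each admissible map
$S^k \rightarrow \mc{K}^{(k)}$ of volume at most $l$ extends to an admissible map
of the $(k+1)$-ball of volume at most $v$.
\end{defn}

Up to $\simeq$, these functions depend only on $G$, and $\delta^1_G$ is the usual
Dehn function. We will use the following comparison, which goes back to Gromov and
White \cite{Gromov83, White}; see \cite{BBFS, ABDY}.

\begin{prop} \label{prop:compare}
If $k \geq 2$ then $\delta^k_G \preceq \FV^{k+1}_G$.
\end{prop}

\section{Random contractions} \label{sec:random}

In this section we prove Theorem~\ref{thmB}. A random contraction cones off any
cycle, but the simplices in the cone have no uniform bound on their diameters. We
first show that a simplex can be replaced by a cellular chain at a cost polynomial
in its diameter. It follows that each simplex in the cone has bounded expected
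cost. This gives a cone inequality, from which the Euclidean inequality is deduced
by induction on dimension.

\subsection{Definition}

Let $\rho$ be a left-invariant, integer-valued metric on $G$ whose balls are
finite. Write $B(D)$ for the ball of radius $D$ about the identity.

\begin{defn} \label{def:rc}
The group $G$ is \emph{randomly contractible} if, for some such $\rho$, there are
constants $A$ and $A(p,R)$, for $p, R \geq 1$, with the following property. For each
integer $D \geq 1$ there are an integer $M \leq AD$ and random maps
$\gamma_0, \ldots, \gamma_M : B(D) \rightarrow B(D)$, defined on a common
probability space, such that:
\begin{enumerate}
\item $\gamma_0$ is the identity map and $\gamma_M$ is the constant map with value $1$;
\item $\|\rho(\gamma_t g, \gamma_{t'} g')\|_p \leq A(p,R)$ whenever
$\rho(g,g') \leq R$ and $|t-t'| \leq 1$.
\end{enumerate}
\end{defn}

For the rest of this section, $G$ is randomly contractible and of type
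$\mathrm{F}_\infty$, and distances are measured using $\rho$. Assign to each cell
of $\mc{K}$ an element of $G$, its \emph{anchor}, equivariantly and so that each
vertex is its own anchor. The position of a cell will always mean the position of
its anchor, and a chain \emph{lies in} a set if all its cells do.

Let $\bB_*$ be the normalised homogeneous bar complex of $G$. Thus $\bB_k$ is
generated by the \emph{simplices} $(g_0, \ldots, g_k) \in G^{k+1}$, where a simplex
with two equal consecutive entries is zero. Both $\bB_*$ and $\bC_*$ are free
resolutions of $\Z$ over $\Z G$. Fix an equivariant chain map
$\iota : \bC_* \rightarrow \bB_*$ which is the identity in degree $0$. Since
$\bC_k$ is finitely generated over $\Z G$, any equivariant map from $\bC_k$ to
$\bB_j$ or $\bC_j$ takes each cell to a chain of bounded norm lying a bounded
distance away.

\begin{lem} \label{lem:prism}
Let $k \geq 0$ and let $z \in \bC_k$ be a cycle lying in $B(D)$, where $D \geq 1$.
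Then $\iota z = \partial y$ for a random chain $y = \sum_{i=1}^m \pm \tau_i$, where
$m \leq CD|z|$ is a fixed integer and each $\tau_i$ is a random $(k+1)$-simplex
with entries in $B(CD)$ satisfying $\|\diam \tau_i\|_p \leq C_p$ for all $p$.
\end{lem}

\begin{proof}
There is a constant $R$ such that $\iota z$ is a signed sum of at most $C|z|$
simplices, each of diameter at most $R$ and with entries in $B(D+R)$. Take the maps
$\gamma_t$ for this ball, and define
$$P_t(g_0, \ldots, g_k) = \sum_{i=0}^k (-1)^i
(\gamma_t g_0, \ldots, \gamma_t g_i, \gamma_{t+1} g_i, \ldots, \gamma_{t+1} g_k).$$
Then $\partial P_t + P_t \partial = \gamma_{t+1} - \gamma_t$. Since $\gamma_M$ is
constant it sends $\iota z$ to zero, so $y = -\sum_{t<M} P_t(\iota z)$ has boundary
$\iota z$. The diameter of a simplex is at most the sum of the distances between
its entries, so the moment bound follows from Definition~\ref{def:rc}~(2).
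\end{proof}

\subsection{The cost of a large simplex}

\begin{prop} \label{prop:psi}
There is an equivariant chain map $\psi : \bB_* \rightarrow \bC_*$, equal to the
identity in degree $0$, with the following property. For each $k \geq 1$ there is
an exponent $q$ such that, if $\tau$ is a $k$-simplex of diameter $w \geq 1$, then
$|\psi(\tau)| \leq Cw^q$ and $\psi(\tau)$ lies within distance $Cw^q$ of the first
entry of $\tau$.
\end{prop}

\begin{proof}
Suppose that $\psi$ has been defined in degrees at most $k$, where $k \geq 0$. In
these degrees $\psi\iota$ is equivariantly chain homotopic to the identity. So there
is an equivariant map $h : \bC_k \rightarrow \bC_{k+1}$ such that
\begin{equation} \label{eq:h}
z = \psi \iota z + \partial h z \qquad \text{for every $k$-cycle $z$.}
\end{equation}
By equivariance it suffices to define $\psi(\tau)$ when $\tau$ is a
$(k+1)$-simplex with first entry $1$. We do this by induction on $w = \diam \tau$.
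Put $z = \psi(\partial \tau)$. This is a cycle, and we need
$\partial\psi(\tau) = z$. Let $w_0 \geq 2$ be a large constant. Only finitely many
such $\tau$ have $w \leq w_0$, and for these we choose any filling of $z$.

Now suppose that $w > w_0$. The bounds in degree $k$ give an integer $s \geq 1$,
independent of $\tau$, such that $|z| \leq w^s$ and $z$ lies in $B(w^s)$. Let
$y = \sum_{i=1}^m \pm\tau_i$ be given by Lemma~\ref{lem:prism}, so that
$m \leq Cw^{2s}$. By Markov's inequality with $p = 4s+2$, the probability that some
$\tau_i$ has diameter greater than $\sqrt{w}$ is at most
$Cw^{2s} \cdot w^{-2s-1}$. This is less than $1$ if $w_0$ is large. We can
therefore fix a value of $y$ in which every $\tau_i$ has diameter at most
$\sqrt{w}$. Then $\psi(y)$ has already been defined, and we set
$$\psi(\tau) = hz + \psi(y).$$
By \eqref{eq:h}, this has boundary $\partial hz + \psi\iota z = z$.

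Let $f(\tau)$ be the larger of $|\psi(\tau)|$ and the greatest distance from the
first entry of $\tau$ to a cell of $\psi(\tau)$. For $w > w_0$ the construction gives
$$f(\tau) \leq C' w^{2s} \big(1 + \max_i f(\tau_i)\big),$$
where $C'$ does not depend on $w_0$ or on the choices made in degree $k+1$. We may
assume that $w_0 \geq 2C'$. Choose $C'' \geq 1$ so that
$f(\tau) \leq C'' w^{4s+2}$ whenever $w \leq w_0$. The same bound then holds for
all $w$ by induction, because
$$C' w^{2s}(1 + C'' w^{2s+1}) \leq 2C'C'' w^{4s+1} \leq C'' w^{4s+2}
\qquad (w > w_0). \qedhere$$
\end{proof}

Proposition~\ref{prop:psi} plays the part of the relational area function in
\cite[Section~6]{Dison}. We now sum these costs over the cells of a cone, instead of
taking their maximum.

\begin{prop} \label{prop:cone}
If $z$ is a $k$-cycle lying in a ball of radius $D \geq 1$, then
$\Fill(z) \leq CD|z|$.
\end{prop}

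\begin{proof}
Translate so that $z$ lies in $B(D)$, and take $y$ from Lemma~\ref{lem:prism}. By
\eqref{eq:h}, every value of $hz + \psi(y)$ is a filling of $z$. With $q$ the
exponent for dimension $k+1$, we obtain
$$\Fill(z) \leq |hz| + \E|\psi(y)|
\leq C|z| + C\sum_{i=1}^m \E (\diam \tau_i)^q \leq CD|z|. \qedhere$$
\end{proof}

\subsection{Euclidean inequalities}

\begin{prop} \label{prop:euclid}
If $k \geq 1$ then $\Fill(z) \leq C|z|^{(k+1)/k}$ for every $k$-cycle $z$.
\end{prop}

\begin{proof}
A $1$-cycle $z$ is a sum of edge loops of total length $|z|$, and a loop of length
$l$ lies in a ball of radius $Cl$. So the case $k=1$ follows from
Proposition~\ref{prop:cone}. Suppose that $k \geq 2$ and that the result holds for
$(k-1)$-cycles.

Call $e$ a \emph{face} of a $k$-cell $\sigma$ if $e$ occurs in $\partial\sigma$.
Choose $a \geq 1$ so that each $k$-cell is within distance $a/2$ of its faces.
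Given a $k$-chain $u$ and the anchor $x$ of one of its cells, let $u_j$ be the part
of $u$ consisting of the cells within distance $ja$ of $x$, and let
$V_j = |u_j| \geq 1$.

\medskip
\noindent\textbf{Claim.} \emph{There is a constant $\epsilon > 0$ with the following
property. If no cell of $\partial u$ is within distance $(m+1)a$ of $x$, and
$\Fill(\partial u_j) \geq V_j/2$ for $1 \leq j \leq m$, then
$V_m \geq \epsilon m^k$.}
\medskip

To prove the claim, let $e$ be a cell of $\partial u_j$, where $1 \leq j \leq m$.
It does not occur in $\partial u$, so it is a face of a cell of $u - u_j$. Hence it
is not a face of any cell of $u_{j-1}$, and its coefficient in $\partial u_j$ equals
its coefficient in $\partial(u_j - u_{j-1})$. Thus
$|\partial u_j| \leq C(V_j - V_{j-1})$, and the inductive hypothesis gives
$V_j \leq C(V_j - V_{j-1})^{k/(k-1)}$. By concavity,
$$V_j^{1/k} - V_{j-1}^{1/k} \geq \frac{V_j - V_{j-1}}{k V_j^{(k-1)/k}} \geq \frac{1}{C}.$$
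The claim follows on summing over $j$.

Now let $z$ be a non-zero $k$-cycle and let $x$ be the anchor of one of its cells.
Since $z_j = z$ for large $j$, there is a least $m \geq 1$ with
$\Fill(\partial z_m) < |z_m|/2$. Write $V = |z_m|$. The claim gives
$\epsilon(m-1)^k \leq V$, and so $m \leq CV^{1/k}$.

Let $u$ be a filling of $\partial z_m$ of least norm, so that $|u| < V/2$. Whichever
cell of $u$ is taken as centre, minimality gives $\Fill(\partial u_j) = |u_j|$ for
all $j$. So the claim shows that each cell of $u$ is within distance $CV^{1/k}$ of a
cell of $\partial u = \partial z_m$. It follows that the cycle $z_m - u$ lies in a
ball of radius $CV^{1/k}$. Its norm is at most $3V/2$, so
Proposition~\ref{prop:cone} gives $\Fill(z_m - u) \leq C' V^{1+1/k}$ for a constant
$C'$.

The remaining cycle $z - z_m + u$ has norm at most $|z| - V/2$. Induction on $|z|$
now shows that $\Fill(z) \leq 4C'|z|^{1+1/k}$, since
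$$C'V^{1+1/k} + 4C'(|z| - V/2)^{1+1/k} \leq 4C'|z|^{1+1/k}. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Propositions~\ref{prop:euclid} and~\ref{prop:compare}, it only remains to bound
the ordinary Dehn function $\delta = \delta^1_G$. The $1$-chain $\psi(g,g')$
contains an edge path from $g$ to $g'$, so the word metric is bounded by a
polynomial in $\rho$.

Consider an edge loop with vertices $1 = g_0, g_1, \ldots, g_l = 1$. It lies in
$B(Cl)$; take the maps $\gamma_t$ for this ball. Join each $\gamma_t g_i$ to
$\gamma_t g_{i+1}$ and to $\gamma_{t+1} g_i$ by shortest edge paths, using the given
loop when $t = 0$ and making the same choices for $i=0$ and $i=l$. This decomposes
the loop into at most $Cl^2$ quadrilaterals. Their perimeters $\pi_j$ satisfy
$\|\pi_j\|_p \leq C_p$ for all $p$, and the area of the loop is at most
$\sum_j \delta(\pi_j)$.

If $l$ is large then, by Markov's inequality, there is a positive probability that
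every $\pi_j$ is at most $\sqrt{l}$. Hence
$\delta(l) \leq Cl^2 \delta(\lfloor\sqrt{l}\rfloor)$ for large $l$, and so
$\delta(l) \leq Cl^5$ by induction. Taking expectations, we now see that the area of
the loop is at most $C\sum_j \E\,\pi_j^5 \leq Cl^2$.
\end{proof}

\section{Forests} \label{sec:forests}

In this section we describe the groups $F_n$ and $T_n$, and the larger space through
which they will be contracted. From now on $n \geq 2$ is fixed and
$S = \R/\Z$.

\subsection{The groups}

The \emph{children} of a map $\phi : [0,1] \rightarrow S$ are the $n$ maps
$x \mapsto \phi((x+j)/n)$, for $j = 0, \ldots, n-1$, in this order. We count $\phi$
among its own descendants. Let $\one : [0,1] \rightarrow S$ be the quotient map. Its
descendants are called \emph{standard}.

\begin{defn}
A \emph{chart} is a continuous map $\phi : [0,1] \rightarrow S$ which is injective
on $[0,1)$ and has only finitely many non-standard descendants. A \emph{forest} is a
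finite set of charts, called its \emph{feet}, such that the sets $\phi([0,1))$
partition $S$. Its \emph{breakpoints} are the points $\phi(0)$.
\end{defn}

To \emph{split} a foot is to replace it by its children. Any sequence of $n$
consecutive feet is the sequence of children of a unique chart, and to \emph{merge}
the feet is to replace them by that chart. An \emph{expansion} of a forest is a
forest obtained from it by splittings. An expansion is determined by the set of
charts that have been split, and this can be any finite set of descendants of the
feet that is closed under taking ancestors.

The charts with image $S$, regarded as homeomorphisms of $S$, form the group $T_n$.
Those fixing $0$ form the subgroup $F_n$. We identify $g \in T_n$ with the forest
$\{g\}$. Both groups are of type $\mathrm{F}_\infty$ \cite{Brown}. They act on
forests by composition, and this action commutes with splitting.

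The expansions of $\one$ are exactly the forests whose feet are all standard. Any
two forests therefore have a common expansion, namely the set of all standard charts
of some large depth. Since a splitting adds $n-1$ feet, the number of feet of any
forest is congruent to $1$ modulo $n-1$.

\begin{defn}
For $g, g' \in T_n$, let $\rho(g,g')$ be the least $N$ such that $g$ and $g'$ have
a common expansion with $(n-1)N+1$ feet.
\end{defn}

This is the number of carets in a reduced tree diagram for $g^{-1}g'$ (compare
\cite{BCS}). It is a left-invariant metric. Indeed, given two expansions of $g'$
obtained by $N$ and $N'$ splittings, the union of the two sets of split charts
defines a common expansion obtained by at most $N+N'$ splittings; this is the
triangle inequality. Balls are finite, because there are finitely many expansions
of $\one$ with a given number of feet, and each can be merged to a single chart in
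finitely many ways. We use the metric $\rho$ on both $T_n$ and $F_n$.

Let $Z(g)$ be the forest obtained from $g$ by splitting all of its non-standard
descendants. Every common expansion of $g$ and $\one$ is an expansion of $Z(g)$.
Thus $\rho(\one,g)$ is the number of non-standard descendants of $g$, and
\begin{equation} \label{eq:ball}
\rho(\one,g') \leq \rho(\one,g) \quad
\text{whenever $Z(g)$ is an expansion of $g'$.}
\end{equation}

\subsection{Marked forests}

\begin{defn}
A \emph{marked forest} is a forest in which one, two or three breakpoints have been
designated as \emph{marks}. The marks cut $S$ into \emph{arcs}, each of which is a
sequence of consecutive feet. A foot is \emph{$R$-shallow} if it is one of the first
$R$ or one of the last $R$ feet of its arc.

Two marked forests differ by an \emph{$R$-move} if one is obtained from the other
by splitting an $R$-shallow foot, or by marking an endpoint of an $R$-shallow foot.
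\end{defn}

We regard $g \in T_n$ as the marked forest with one foot and with mark $g(0)$.

\section{Pulling down} \label{sec:pull}

In this section we define a random map $\Pi$ which pulls marked forests down to
$T_n$. The important property is Proposition~\ref{prop:pull}: the cost of a move has
moments that are bounded independently of the number of feet.

\subsection{Weighted polygons}

Let $P$ be a convex polygon whose vertices carry distinct real weights. We allow
$P$ to be a single edge. Two vertices are \emph{linked} if, on one of the two
boundary paths between them, every interior vertex is lighter than both of them. In
particular, adjacent vertices are linked.

\begin{lem} \label{lem:polygon}
The linked pairs are the edges of a triangulation $\Delta(P)$ of $P$. If an edge of
$\Delta(P)$ cuts off a subpolygon $P'$, then $\Delta(P)$ restricts to $\Delta(P')$.
\end{lem}

\begin{proof}
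The first statement is clear if $P$ has at most three vertices. Otherwise, the
lightest vertex $v$ is linked only to its two neighbours, and two other vertices are
linked in $P$ if and only if they are linked after $v$ is deleted. The statement
follows by induction.

Deleting vertices does not destroy links between the vertices that remain. So each
edge of the triangulation that $\Delta(P)$ induces on $P'$ is an edge of
$\Delta(P')$. The two triangulations therefore coincide.
\end{proof}

\subsection{The map $\Pi$}

All breakpoints lie in the countable set $\Z[1/n]/\Z$. Give the points $b$ of this
set independent weights $\omega(b)$, uniformly distributed in $(0,1)$. We discard
the null event that two weights are equal.

Consider an arc of a marked forest $X$, with feet $\phi_1, \ldots, \phi_d$ and
breakpoints $b_0, \ldots, b_d$ in order. Its \emph{polygon} $P$ has vertices
$0, \ldots, d$. The vertex $i$ has weight $\omega(b_i)$ if $0<i<d$, and the vertices
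$0$ and $d$ have weights $-1$ and $0$ respectively.

For each edge $(i,j)$ of $\Delta(P)$, with $i<j$, we define a list $\Lambda(i,j)$ of
at most $n-1$ consecutive charts running from $b_i$ to $b_j$. Put
$\Lambda(i-1,i) = (\phi_i)$. If $j-i \geq 2$, there is a unique triangle of
$\Delta(P)$ with vertices $i<m<j$. In this case concatenate $\Lambda(i,m)$ and
$\Lambda(m,j)$ and, if the result has at least $n$ entries, merge the first $n$ of
them. The list obtained has at most $n-1$ entries, and is defined to be
$\Lambda(i,j)$. We call $\Lambda(0,d)$ the \emph{list of the arc}.

\begin{defn}
Concatenate the lists of the arcs of $X$ in cyclic order, starting from the mark
with the least representative in $[0,1)$. Merge the first $n$ entries repeatedly
until a single chart remains. This chart is $\Pi(X) \in T_n$.
\end{defn}

The last step is possible because the concatenated list is a forest, so that its
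length is congruent to $1$ modulo $n-1$. Three properties are immediate:
$X$ is an expansion of $\Pi(X)$; we have $\Pi(g) = g$ for $g \in T_n$; and
$\Pi(X) \in F_n$ whenever $0$ is a mark of $X$.

\begin{prop} \label{prop:pull}
If $X$ and $X'$ differ by an $R$-move, where $R \geq 1$, then
$$\big\| \rho(\Pi(X), \Pi(X')) \big\|_p \leq C_p R \qquad \text{for all $p \geq 1$.}$$
\end{prop}

\begin{proof}
Say $X'$ is obtained from $X$ by a splitting or a marking in the arc $\alpha$, whose
breakpoints are $b_0, \ldots, b_d$. There are at most two other arcs of $X$. They
are also arcs of $X'$, with the same lists.

Let $I = \{b_i : R < i < d-R\}$, which may be empty. The points of $I$ are
consecutive interior breakpoints of a single arc of $X'$, and the feet between them
are the same in $X$ and $X'$. Let $J$ be the set of all other breakpoints of $X'$ in
the closed arc $\alpha$. Then $|J| \leq 2R+n+1$. Put
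$\theta = \max_{b \in J} \omega(b)$.

Read $I$ from left to right, and call a point a \emph{left record} if it is heavier
than all the earlier points of $I$. List the left records $l_1, l_2, \ldots$ in
order, stopping at the first whose weight exceeds $\theta$, or at the last if there
is none such. Say the list is $l_1, \ldots, l_s$. Reading from right to left gives
$r_1, \ldots, r_t$ in the same way. Since the heaviest point of $I$ is the last
record from either side, these points occur in the order
$$l_1 < \cdots < l_s \leq r_t < \cdots < r_1,$$
where $l_1$ and $r_1$ are the first and last points of $I$. Let $K$ be the set of
these points. If $I$ is empty, take $K = \emptyset$ and $s=t=0$.

\medskip
\noindent\textbf{Claim.} \emph{Consecutive points of $K$ are linked, both in the
polygon of $X$ which contains $I$ and in the polygon of $X'$ which contains $I$.}
\medskip

The points between $l_i$ and $l_{i+1}$ are lighter than both, and similarly for
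$r_{i+1}$ and $r_i$. Suppose that $l_s \neq r_t$. Then some point of $I$ has weight
greater than $\theta$, since otherwise $l_s$ and $r_t$ would both be the heaviest
point. So $l_s$ and $r_t$ both have weight greater than $\theta$. On the other hand,
the points of $I$ before $l_s$ or after $r_t$, and the vertices outside $I$, all have
weight at most $\theta$. These are the interior vertices of the boundary path from
$r_t$ to $l_s$ which runs around the outside of the polygon. This proves the claim.

\medskip
By Lemma~\ref{lem:polygon}, the triangulation under the edge joining two consecutive
points of $K$ depends only on the weights of those points and of the points between
them. The list $\Lambda$ of this edge is therefore the same for $X$ and for $X'$.
Let $W$ be the forest made up of:
\begin{itemize}
\item the lists of the edges joining consecutive points of $K$;
\item the feet of $X$ in $\alpha$ which do not lie between points of $I$;
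\item the lists of the arcs of $X$ other than $\alpha$.
\end{itemize}
Define $W'$ in the same way, using the feet of $X'$ in the second item. Then $W'$
either equals $W$ or is obtained from it by one splitting.

In the polygon of $\alpha$, the vertices in $K$ and the vertices outside $I$ span a
subpolygon whose sides are edges of the triangulation. Working through the triangles
of this subpolygon, we see that the list of $\alpha$ is obtained by merges from the
part of $W$ in $\alpha$. Hence $W$ is an expansion of $\Pi(X)$. For the same reason
$W'$ is an expansion of $\Pi(X')$. So $W'$ is a common expansion of $\Pi(X)$ and
$\Pi(X')$. It has at most $(n-1)(|J|+|K|+2)$ feet, and thus
\begin{equation} \label{eq:cost}
\rho(\Pi(X), \Pi(X')) \leq |J| + s + t + 2.
\end{equation}

It remains to bound $s$ and $t$. Extend the weights of $I$, read from the left, to
an infinite sequence of independent uniform variables, independent of the weights of
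$J$. Let $\xi_j$ be the value of its $j^\text{th}$ record. Given $\xi_j$, the next
record is uniform in $(\xi_j,1)$, and so $\E(1-\xi_j) = 2^{-j}$. If $s>j$ then
$\xi_j \leq \theta$. Since $J$ is disjoint from $I$, it follows that
$$\mathbb{P}(s>j) \leq \sum_{b \in J} \mathbb{P}\big(\xi_j \leq \omega(b)\big)
= |J|\,2^{-j}.$$
The same bound holds for $t$. Thus $\|s\|_p$ and $\|t\|_p$ are at most $C_p|J|$, and
the result follows from \eqref{eq:cost}.
\end{proof}

\section{Contracting $F_n$ and $T_n$} \label{sec:contract}

We now construct two families of paths of marked forests. The first contracts $F_n$
to a point, and the second carries $T_n$ into $F_n$. Neither involves any
randomness. Theorem~\ref{thmC} is obtained by applying $\Pi$ to them.

\subsection{Sweeps}

Let $Y$ be a forest having $0$ as a breakpoint, and regard its feet as running from
left to right across $[0,1]$. The \emph{sweep} of $Y$ is the following process. Its
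state is a forest together with a \emph{pointer}, which is a breakpoint regarded as a
point of $[0,1]$. The initial state is $Y$ with the pointer at $0$. At each step we
apply the first of the following rules that is applicable.
\begin{enumerate}
\item If the $n$ feet immediately to the left of the pointer are the children of a
standard chart, merge them.
\item If the foot immediately to the right of the pointer is not standard, split it.
\item If there is a foot to the right of the pointer, move the pointer past one foot.
\item Do nothing.
\end{enumerate}
Let $X_t(Y)$ be the forest after $t$ steps, marked at $0$ and at the image of the
pointer in $S$. Rules (1) and (2) are $1$-moves. Rule (3) is achieved by marking the
new position of the pointer and unmarking the old one, as necessary. So consecutive
terms $X_t(Y)$ are joined by at most two $1$-moves.

\begin{lem} \label{lem:sweeplength}
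Let $g \in F_n$ and let $N = \rho(\one,g)$. Then $X_0(g) = g$, and $X_t(g) = \one$
for $t \geq (n+1)N+1$. Furthermore, $Z(g)$ is an expansion of every $X_t(g)$.
\end{lem}

\begin{proof}
Rule (2) splits each of the $N$ non-standard descendants of $g$ once, and rule (3)
passes each of the $(n-1)N+1$ feet of $Z(g)$ once. All feet to the left of the
pointer are standard. If all the children of a standard chart become feet to the
left of the pointer, then the last child is the last to do so, and rule (1) merges
them at the next step. The final forest thus consists of standard charts and does not
contain all the children of any standard chart. So it is $\one$, and there have been
$N$ merges. The last assertion holds because only non-standard charts are split.
\end{proof}

\begin{lem} \label{lem:sweep}
Let $g, g' \in F_n$ with $\rho(g,g') \leq R$, where $R \geq 1$. Then, for every
$t$, the marked forests $X_t(g)$ and $X_t(g')$ are joined by a sequence of at most
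$4nR$ moves, each of which is an $nR$-move.
\end{lem}

\begin{proof}
We can pass from $g$ to $g'$ by at most $R$ splittings followed by at most $R$
merges, through forests that have at most $nR$ feet and have $0$ as a breakpoint. So
it suffices to prove the following. If $Y$ is such a forest and $Y'$ is obtained by
splitting a foot $y$ of $Y$, then $X_t(Y)$ and $X_t(Y')$ are joined by at most $2n$
moves, each an $nR$-move.

Let $t_0$ be the first time, in the sweep of $Y$, at which the pointer is at the left
end of $y$ and rule (1) is not applicable. Until this time the two sweeps perform the
same steps. So if $t \leq t_0$, then $X_t(Y')$ is obtained from $X_t(Y)$ by splitting
$y$. The feet from $y$ to the point $1$ are still feet of $Y$, so there are at most
$nR$ of them. Hence $y$ is $nR$-shallow, and a single move suffices.

Suppose that $y$ is not standard. Then the next step in the sweep of $Y$ splits $y$,
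and so $X_{t+1}(Y) = X_t(Y')$ for all $t \geq t_0$.

Suppose instead that $y$ is standard. Then the next step in the sweep of $Y$ moves
the pointer past $y$. The next $n+1$ steps in the sweep of $Y'$ move the pointer past
the $n$ children of $y$ and merge them. No other merge intervenes, since rule (1)
requires the foot to the left of the pointer to be a last child. So
$X_t(Y) = X_{t+n}(Y')$ for all $t > t_0$.

In either case, for $t>t_0$ the forests $X_t(Y)$ and $X_t(Y')$ are at most $n$ steps
apart in one of the two sweeps.
\end{proof}

\subsection{Descents}

Every forest has a unique foot $\phi$ with $0 \in \phi([0,1))$; call it the
\emph{active} foot. The \emph{descent} of $g \in T_n$ begins with the forest $g$. At
each step it splits the active foot $\phi$ if $\phi(0) \neq 0$, and otherwise does
nothing. Let $X^*_t(g)$ be the forest after $t$ steps, marked at $g(0)$ and at the
initial point of the active foot.

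A step is achieved by splitting the active foot, marking the initial point of the new
active foot and unmarking that of the old one, as necessary. So consecutive terms
$X^*_t(g)$ are joined by at most three $n$-moves. An active foot with
$\phi(0) \neq 0$ is not standard. Hence $Z(g)$ is an expansion of every $X^*_t(g)$,
and $0$ is a mark of $X^*_t(g)$ for all $t \geq \rho(\one,g)$.

\begin{lem} \label{lem:descent}
Let $g, g' \in T_n$ with $\rho(g,g') \leq R$, where $R \geq 1$. Then, for every
$t$, the marked forests $X^*_t(g)$ and $X^*_t(g')$ are joined by a sequence of at
most $8R+2$ moves, each of which is an $nR$-move.
\end{lem}

\begin{proof}
We may assume that $g \neq g'$. Let $Y$ be a common expansion obtained from each of
$g$ and $g'$ by at most $R$ splittings, and let $y$ be its active foot. The descent
of $g$ splits successive ancestors of $y$ until, at some time $t_0 \leq R$, either $y$
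has become active or $0$ has become a mark. At this time the forest has $Y$ as an
expansion. Define $t_0' \leq R$ similarly for $g'$. It suffices to join
$X = X^*_{t_0+t}(g)$ to $X' = X^*_{t_0'+t}(g')$ by at most $2R+2$ moves, since at
most $6R$ further moves are needed to correct the times.

If $y(0) = 0$, then both descents have stopped by these times, and both $X$ and $X'$
are marked at $0$. In this case let $U = S$. If $y(0) \neq 0$, then both descents
reach $y$ and afterwards perform the same splittings inside $y$, so that $X$ and $X'$
have the same active foot. In this case let $U$ be the complement of $y((0,1))$.

In both cases $X$ and $X'$ have the same feet outside $U$, and their feet in $U$ have
the corresponding part of $Y$ as a common expansion. This part has at most $nR$ feet,
and its breakpoints include $g(0)$ and $g'(0)$. Starting from $X$, split feet in $U$
until they agree with $Y$. Then mark $g'(0)$, unmark $g(0)$ unless it is a mark of
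$X'$, and merge feet in $U$ to reach $X'$. At every stage $U$ contains a mark and at
most $nR$ feet, so each of these operations is an $nR$-move.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

Combining Proposition~\ref{prop:pull} with Lemma~\ref{lem:sweep} and the triangle
inequality for $\|\cdot\|_p$, we find that, for $g, g' \in F_n$ and
$|t-t'| \leq 1$,
\begin{equation} \label{eq:main}
\big\| \rho\big(\Pi X_t(g), \Pi X_{t'}(g')\big) \big\|_p
\leq C_p \big(1+\rho(g,g')\big)^2.
\end{equation}
By Lemma~\ref{lem:descent}, the same estimate holds for $g, g' \in T_n$ with $X^*$ in
place of $X$. Since $Z(g)$ is an expansion of both $\Pi X_t(g)$ and $\Pi X^*_t(g)$,
it follows from \eqref{eq:ball} that each of these maps preserves balls about $\one$.

Let $D \geq 1$. For $F_n$, take $\gamma_t(g) = \Pi X_t(g)$ and $M = (n+1)D+1$. The
conditions of Definition~\ref{def:rc} hold by Lemma~\ref{lem:sweeplength} and
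\eqref{eq:main}.

For $T_n$, take $\gamma_t(g) = \Pi X^*_t(g)$ for $0 \leq t \leq D$. If $g \in B(D)$
then $0$ is a mark of $X^*_D(g)$, so $\gamma_D(g) \in F_n \cap B(D)$. Let $\Pi'$ be a
copy of $\Pi$ defined using an independent family of weights, and set
$$\gamma_{D+t}(g) = \Pi' X_t(\gamma_D g) \qquad \text{for } 0 \leq t \leq (n+1)D+1.$$
The two definitions of $\gamma_D$ agree, and the last map is constant with value
$\one$. Condition (2) of Definition~\ref{def:rc} has already been verified for times
up to $D$. For later times, apply \eqref{eq:main} conditionally on the first family
of weights. For $|t-t'| \leq 1$ this gives
$$\E\,\rho(\gamma_{D+t}g, \gamma_{D+t'}g')^p
\leq C_p\,\E\big(1+\rho(\gamma_D g, \gamma_D g')\big)^{2p}
\leq C_p\big(1+\rho(g,g')\big)^{4p},$$
where the second inequality is the estimate for descents with exponent $2p$. This
completes the proof. \qed

\section{Lower bounds} \label{sec:lower}

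The lower bounds come from free abelian subgroups onto which the group coarsely
retracts. The argument is standard, and we include it for completeness.

\begin{prop} \label{prop:lower}
If $G$ is $F_n$ or $T_n$ and $k \geq 1$, then $l^{(k+1)/k} \preceq \FV^{k+1}_G(l)$
and $l^{(k+1)/k} \preceq \delta^k_G(l)$.
\end{prop}

\begin{proof}
Choose $k+1$ standard charts with disjoint images, and let $a_0, \ldots, a_k$ be
their initial points. For each $i$, choose $g_i \in F_n$ which is supported in the
$i^\text{th}$ image and has right derivative $1/n$ at $a_i$. These elements commute.
Let $\lambda_i(g)$ be the base $n$ logarithm of the right derivative of $g^{-1}$ at
$a_i$, and let $\lambda = (\lambda_0, \ldots, \lambda_k) : G \rightarrow \Z^{k+1}$.
Then $\lambda(g_0^{m_0} \cdots g_k^{m_k}) = (m_0, \ldots, m_k)$, so the $g_i$
generate a copy of $\Z^{k+1}$. By the chain rule, $\lambda(gs) - \lambda(g)$ is
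bounded independently of $g$ for each fixed $s \in G$.

By coning, extend $\lambda$ to a continuous map
$\lambda : \mc{K}^{(k+1)} \rightarrow \R^{k+1}$ under which the smallest subcomplex
containing any given cell has image of bounded diameter. Give $\R^{k+1}$ its unit
cubical structure, and extend the inclusion $\Z^{k+1} \rightarrow G$ to an
equivariant cellular map $j : \R^{k+1} \rightarrow \mc{K}^{(k+1)}$ that is admissible
on each $k$-cube. The composite $\lambda j$ moves points a bounded distance.

Let $\Sigma$ be the restriction of $j$ to the boundary of $[0,m]^{k+1}$. This is an
admissible sphere of volume at most $Cm^k$. The map $\lambda\Sigma$ has winding
number one about each point of the cube $[C,m-C]^{k+1}$. So if $c$ is any chain
filling the cycle defined by $\Sigma$, then this cube is contained in a bounded
neighbourhood of the $\lambda$-images of the anchors of the cells of $c$. Hence
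$|c| \geq m^{k+1}/C$ for large $m$. A ball filling $\Sigma$ defines such a chain,
with norm at most the volume of the ball. Both inequalities follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The groups $F_n$ and $T_n$ are of type $\mathrm{F}_\infty$, and they are randomly
contractible by Theorem~\ref{thmC}. The upper bounds are therefore given by
Theorem~\ref{thmB}, and the lower bounds by Proposition~\ref{prop:lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDDY} A.~Abrams, N.~Brady, P.~Dani, M.~Duchin and R.~Young. Pushing
fillings in right-angled Artin groups. \emph{J. London Math. Soc.}, 87:663--688, 2013.

\bibitem{ABDY} A.~Abrams, N.~Brady, P.~Dani and R.~Young. Homological and
homotopical Dehn functions are different. \emph{Proc. Natl. Acad. Sci. USA},
110:19206--19212, 2013.

\bibitem{AWP} J.~M. Alonso, X.~Wang and S.~J. Pride. Higher-dimensional
isoperimetric (or Dehn) functions of groups. \emph{J. Group Theory}, 2:81--112, 1999.

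\bibitem{BelkBrown} J.~M. Belk and K.~S. Brown. Forest diagrams for elements of
Thompson's group $F$. \emph{Internat. J. Algebra Comput.}, 15:815--850, 2005.

\bibitem{BBFS} N.~Brady, M.~R. Bridson, M.~Forester and K.~Shankar. Snowflake
groups, Perron--Frobenius eigenvalues and isoperimetric spectra. \emph{Geom. Topol.},
13:141--187, 2009.

\bibitem{Brown} K.~S. Brown. Finiteness properties of groups. \emph{J. Pure Appl.
Algebra}, 44:45--75, 1987.

\bibitem{BrownGeoghegan} K.~S. Brown and R.~Geoghegan. An infinite-dimensional
torsion-free $\mathrm{FP}_\infty$ group. \emph{Invent. Math.}, 77:367--381, 1984.

\bibitem{BCS} J.~Burillo, S.~Cleary and M.~Stein. Metrics and embeddings of
generalizations of Thompson's group $F$. \emph{Trans. Amer. Math. Soc.},
353:1677--1689, 2001.

\bibitem{Dison} W.~J. Dison. \emph{Isoperimetric functions for subdirect products
and Bestvina-Brady groups}. PhD thesis, Imperial College London, 2008.
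arXiv:0810.4060.

\bibitem{Farley} D.~S. Farley. Finiteness and CAT(0) properties of diagram groups.
\emph{Topology}, 42:1065--1082, 2003.

\bibitem{Gromov83} M.~Gromov. Filling Riemannian manifolds. \emph{J. Differential
Geom.}, 18:1--147, 1983.

\bibitem{Gromov93} M.~Gromov. \emph{Asymptotic invariants of infinite groups}.
London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem{Guba98} V.~S. Guba. Polynomial upper bounds for the Dehn function of
R.~Thompson group $F$. \emph{J. Group Theory}, 1:203--211, 1998.

\bibitem{Guba00} V.~S. Guba. Polynomial isoperimetric inequalities for Richard
Thompson's groups $F$, $T$, and $V$. In \emph{Algorithmic problems in groups and
semigroups}. Birkh\"auser, 2000.

\bibitem{Guba06} V.~S. Guba. The Dehn function of Richard Thompson's group $F$ is
quadratic. \emph{Invent. Math.}, 163:313--342, 2006.

\bibitem{GubaSapir} V.~S. Guba and M.~V. Sapir. The Dehn function and a regular set
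of normal forms for R.~Thompson's group $F$. \emph{J. Austral. Math. Soc. Ser. A},
62:315--328, 1997.

\bibitem{GMPR} L.~J. Guibas, E.~M. McCreight, M.~F. Plass and J.~R. Roberts. A new
representation for linear lists. In \emph{Proc. 9th ACM Symposium on Theory of
Computing}, pages 49--60, 1977.

\bibitem{LeuzingerYoung} E.~Leuzinger and R.~Young. Filling functions of arithmetic
groups. \emph{Ann. of Math.}, 193:733--792, 2021.

\bibitem{Migliorini} M.~Migliorini. The Dehn function of Thompson's group $T$ is
quadratic. Preprint, 2024.

\bibitem{Riley} T.~R. Riley. Higher connectedness of asymptotic cones.
\emph{Topology}, 42:1289--1352, 2003.

\bibitem{SeidelAragon} R.~Seidel and C.~R. Aragon. Randomized search trees.
\emph{Algorithmica}, 16:464--497, 1996.

\bibitem{Stein} M.~Stein. Groups of piecewise linear homeomorphisms. \emph{Trans.
Amer. Math. Soc.}, 332:477--514, 1992.

\bibitem{Weis} J.~Weis. Polynomial filling functions of sublevel sets in CAT(0) cube
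complexes. arXiv:2610.06276, 2026.

\bibitem{Wenger} S.~Wenger. Isoperimetric inequalities of Euclidean type in metric
spaces. \emph{Geom. Funct. Anal.}, 15:534--554, 2005.

\bibitem{White} B.~White. Mappings that minimize area in their homotopy classes.
\emph{J. Differential Geom.}, 20:433--446, 1984.

\bibitem{Young} R.~Young. Homological and homotopical higher-order filling functions.
\emph{Groups Geom. Dyn.}, 5:683--690, 2011.

\bibitem{Zaremsky} M.~C.~B. Zaremsky. Some open problems. Online problem list, 2026.
Numbering as quoted in \cite{Weis}.

\bibitem{Zhang} J.~Zhang. The Dehn function of the generalized Thompson group is
quadratic. Preprint.

\end{thebibliography}
\end{document}
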